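\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Leb}{\mathcal{L}^{2d}}
\newcommand{\eps}{\varepsilon}

\title{Cauchy--Lipschitz estimates at almost every point\\ for second order equations with H\"older forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the equation $\ddot X=F(t,X,\dot X)$ in $\R^d$ has exactly one solution for almost every initial datum when $F$ is $C^\alpha$ in the position variable with $\alpha>1/2$. Uniqueness holds among all solutions, in every dimension: no compressibility condition or other selection principle is imposed. At almost every initial datum we recover the full Gronwall estimate of the Lipschitz theory. In particular, almost no geodesic of a $C^{1,\alpha}$ metric branches. These conclusions fail for every $\alpha<1/2$. The main tool is a Kakeya type estimate for well-spaced families of curves, valid in all dimensions.
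\end{abstract}

\tableofcontents

\section{Introduction}
We consider, for $d\ge1$, the Cauchy problem
\begin{equation}\label{ode}
\ddot X(t)=F(t,X(t),\dot X(t))\quad\text{for a.e. }t\in[0,T],\qquad (X(0),\dot X(0))=z\in\R^{2d},
\end{equation}
with $X\in W^{2,1}(0,T;\R^d)$. It includes Newton's law and the geodesic equation. We also call $Z=(X,\dot X)$ a solution. It is an integral curve of $\mathbf B(t,x,v)=(v,F(t,x,v))$, and the continuity equation of $\mathbf B$ is the Liouville equation
\begin{equation}\label{liou}
\partial_tf+v\cdot\nabla_xf+\operatorname{div}_v(Ff)=0.
\end{equation}
A H\"older continuous $F$ gives existence for \eqref{ode} but not uniqueness. For instance, Hartman \cite{Har} found branching geodesics for $C^{1,\alpha}$ metrics with any $\alpha<1$. We ask when such branching is confined to a null set of initial data.

The theory of DiPerna and Lions \cite{DL} and Ambrosio \cite{Amb} answers a weaker question. For a Sobolev or $BV$ field with bounded divergence, it gives uniqueness among regular Lagrangian flows, that is, among flows which compress Lebesgue measure by a bounded factor. Crippa and De Lellis \cite{CD} made the theory quantitative for Sobolev fields. Nguyen \cite{Ngu} did so for $BV$ fields and their singular integrals, by means of a Kakeya maximal operator. None of these results constrains solutions that travel inside a null set. Almost everywhere uniqueness among all solutions holds for $W^{1,p}$ fields when $p$ exceeds the dimension \cite{CC}, but it fails when $p$ is below the dimension \cite{BCD,Kum}. For first order systems it also fails for every non-Osgood modulus of continuity \cite{CK}.

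Second order equations have more structure. Champagnat and Jabin \cite{CJ} constructed a unique measure preserving flow for forces $F(x)$ in $H^{3/4}\cap L^\infty$, and showed that their estimates cannot hold below half a derivative. They left open the optimality of $3/4$, and noted that uniqueness among all solutions was unknown. The range below $3/4$ is still listed as open in \cite{Li}. In another direction, Colombo, Hess-Childs and Rowan \cite{CHR} recently found the threshold $C^{1/2}$ for first order equations driven by random fields with independent scales. There the cancellations come from the randomness.

In this paper the force is deterministic. We assume that $F$ is Borel, of class $C^1$ in $v$, and that
\begin{gather}
|F(t,x,v)|\le C_0(1+|x|+|v|),\qquad |\nabla_vF(t,x,v)|\le C_0,\label{H1}\\
|F(t,x,v)-F(t,x',v)|+|\nabla_vF(t,x,v)-\nabla_vF(t,x',v)|\le C_R|x-x'|^\alpha\label{H2}
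\end{gather}
for every $R$ and all $|x|,|x'|,|v|\le R$. No regularity in $t$ is required.

\medskip\noindent\textbf{Main Theorem.} \textit{Let $d\ge1$ and $1/2<\alpha<1$, and assume \eqref{H1} and \eqref{H2}. Then \eqref{ode} has exactly one solution for almost every $z\in\R^{2d}$. More precisely, there is a lower semicontinuous $g:\R^{2d}\to[0,\infty]$ with
\begin{equation}\label{tail}
\Leb(B_R\cap\{g>\lambda\})\le C(R)\,\lambda^{-(2\alpha-1)/8}\qquad\text{for all }R,\lambda\ge1,
\end{equation}
and with the following property. If $g(z)<\infty$ and $Z$ solves \eqref{ode}, then every curve $Z'=(Y,\dot Y)$ with $Y\in W^{2,1}(0,T;\R^d)$ satisfies
\begin{equation}\label{main}
\sup_{t\in[0,T]}|Z'_t-Z_t|\le e^{g(z)}\Big(|Z'_0-z|+\int_0^T|\ddot Y(t)-F(t,Z'_t)|\,dt\Big).
\end{equation}}

The constant in \eqref{main} depends on $z$ alone and not on the competitor. So every consistent approximation of \eqref{ode} converges for almost every datum, with an error linear in its residual. We are not aware of an earlier almost everywhere uniqueness theorem of this generality for any $\alpha<1$. In Section 5 we deduce uniqueness for \eqref{liou} among nonnegative measure solutions with absolutely continuous initial datum, and the following statement.

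\begin{proposition}\label{geo}
Let $M$ be a smooth manifold with a Riemannian or pseudo-Riemannian metric of class $C^{1,\alpha}_{loc}$, $\alpha>1/2$. For almost every $w\in TM$, any two geodesics with initial velocity $w$ coincide on their common interval of definition.
\end{proposition}

Here is the idea of the proof. Write $F=\sum_\mu F_\mu$, where $F_\mu$ has frequency $\mu$ in $x$ and size $\mu^{-\alpha}$. Let $Z'$ be a solution at distance $r$ from a typical solution $Z$. Frequencies $\mu\ge r^{-2}$ change its velocity by much less than $r$, because $\alpha>1/2$. For $\mu\le r^{-1}$ it suffices to control $\int\nabla_xF_\mu\,dt$ along translates of $Z$, as in \cite{CG,CHR}. Velocity averaging \cite{GLPS} suggests that this integral has size $\mu^{1/2-\alpha}$.

The difficulty lies in the range $r^{-1}\le\mu\le r^{-2}$, since $Z'$ may be one of the rare curves along which $F_\mu$ does not average out. Suppose that such a curve exists near many trajectories. Choosing one in each $r$-ball of phase space, we obtain a well-spaced family of about $r^{-2d}$ curves. Theorem \ref{xray} shows that, however they are chosen,
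\[
\operatorname{average}_{Z'}\Big|\int F_\mu(t,Z'_t)\,dt\Big|\lesssim r\mu^{\frac12-\alpha+\eps}\ll r .
\]
This restores a Lipschitz estimate at scale $r$, and we conclude by induction on scales.

The geometric core of Theorem \ref{xray} is that a well-spaced family cannot be compressed at resolution $1/\mu$, except during a short time. Let $D(b,p)$ be the mean logarithm of its density at resolution $2^{-b}$ in position and $2^{-p}$ in velocity. Positions at two times determine the velocity, and up to errors this gives
\[
D(b,p)\le\tfrac12D(b-k,p)+\tfrac12D(b,p+k).
\]
With small steps $k$, the associated random walk stays close to the line $b+p=\text{const}$. It therefore reaches the scales at which the family is uniform by assumption. One step is an entropy form of Bourgain's bush argument \cite{Bou}, combined with Wolff's two-ends reduction \cite{Wol}. Multiscale counting in phase space appears in \cite{CPZ}. Guth, Solomon and Wang \cite{GSW} proved sharp incidence bounds for well-spaced straight tubes in $\R^2$ and $\R^3$ by a Fourier method. We pass from density bounds to cancellation with a variant of the multiplier of Jabin, Lin and Tadmor \cite{JLT}.

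The exponent $1/2$ cannot be lowered, even for autonomous potential forces.

\begin{proposition}\label{counter}
For every $d\ge2$ there is a bounded potential $U$, belonging to $C^{1,\alpha}(\R^d)$ for all $\alpha<1/2$, such that $\ddot X=-\nabla U(X)$ has more than one solution for a set of initial data of positive measure. For some $E>\sup U$, the conclusion of Proposition \ref{geo} fails for the metric $(E-U)|dx|^2$.
\end{proposition}

The proof is in the Appendix. We do not settle the endpoint $\alpha=1/2$. We also do not treat discontinuous forces, so our theorem does not contain that of \cite{CJ}.

\section{Notation and preliminary results}
\noindent$\bullet$ Points of phase space are written $h=(h^x,h^v)$. The Fourier variables of $(x,v)$ are $(\xi,\zeta)$, and $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$.\\
$\bullet$ A dyadic number is an integer power of $2$. Dyadic intervals are half-open, and $t_I$ is the left endpoint of $I$.\\
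$\bullet$ A $(\sigma,\tau)$-\emph{box} is the product of a cube of side $\sigma\tau$ in $x$ and a cube of side $\sigma$ in $v$. The boxes of the standard grid are called $(\sigma,\tau)$-\emph{cells}. We put $\|h\|_{\sigma,\tau}=|h^x|/(\sigma\tau)+|h^v|/\sigma$.\\
$\bullet$ $F=\sum_{\mu\ge1}F_\mu$, with $\mu$ dyadic, is the Littlewood--Paley decomposition in $x$. For $\mu\ge2$ the spectrum of $F_\mu$ lies in $\{\mu/2\le|\xi|\le2\mu\}$.\\
$\bullet$ $A\lesssim B$ means $A\le CB$. The constants depend on $d$ and $L$ in Sections 2 and 3, and on $d$, $\alpha$ and $F$ in Section 4.

\medskip\noindent\textbf{2.1} \textit{Entropy.} For random variables with finitely many values, $H(A)$ is the Shannon entropy and $H(A\,|\,B)=H(A,B)-H(B)$. Conditioning decreases entropy, that is,
\begin{equation}\label{submod}
H(A,B,B')+H(A)\le H(A,B)+H(A,B').
\end{equation}
We say that $B$ \emph{determines $A$ up to $M$ values} if $A$ takes at most $M$ values once $B$ is fixed. In that case $H(A,B)\le H(B)+\log M$.

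\medskip\noindent\textbf{2.2} \textit{Well-spaced families of curves.}
\begin{definition}
Let $0<r\le1\le L$. A finite set $\Gamma$ of curves $Z=(X,\dot X)$, $X\in C^1([0,1];\R^d)$, is an $(r,L)$-family if the following hold.

\textup{(i)} For each $t$, a ball of radius $r$ in $\R^{2d}$ contains $Z_t$ for at most $L$ curves $Z\in\Gamma$.

\textup{(ii)} The difference $\Delta$ of any two curves of $\Gamma$ satisfies, for all $s,t\in[0,1]$,
\begin{equation}\label{ii}
|\Delta^v_s-\Delta^v_t|\le L\big(r+|\Delta^x_t|+|s-t|\,|\Delta^v_t|\big).
\end{equation}
\end{definition}
In the next two lemmas $\Delta$ is such a difference.

\begin{lemma}\label{dist}
If $r\le\sigma\le1$ and $|s-t|\le\tau\le1$, then $1+\|\Delta_s\|_{\sigma,\tau}\lesssim1+\|\Delta_t\|_{\sigma,\tau}$. Hence the curves of $\Gamma$ that lie in one $(\sigma,\tau)$-box at time $t$ lie in $O(1)$ $(\sigma,\tau)$-cells at time $s$.
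\end{lemma}
\begin{proof}
By \eqref{ii}, $|\Delta^v|\lesssim\sigma(1+\|\Delta_t\|_{\sigma,\tau})$ between $s$ and $t$. Now integrate $\dot\Delta^x=\Delta^v$.
\end{proof}

For $\mu\ge1/r$ and $r\le\sigma\le1$ we set
\[
\omega_\sigma(h)=(\mu/\sigma)^d\big(1+\mu|h^x|+|h^v|/\sigma\big)^{-2d-1}.
\]

\begin{lemma}\label{transport}
Let $m(h)=(\mu/\sigma)^dm_0(\mu h^x,h^v/\sigma)$, where $m_0$ ranges over a bounded subset of the Schwartz class. For $[t_0,t_1]\subset[0,1]$,
\[
\Big|\int_{t_0}^{t_1}\Delta^v_t\cdot\nabla_xm(\Delta_t)\,dt\Big|\lesssim\omega_\sigma(\Delta_{t_0})+\omega_\sigma(\Delta_{t_1})+\mu r\int_{t_0}^{t_1}\omega_\sigma(\Delta_t)\,dt .
\]
\end{lemma}
\begin{proof}
Write $\|h\|=\mu|h^x|+|h^v|/\sigma$. Cut $[t_0,t_1]$ into intervals $[s,s']$ of length $1/(2L\mu\sigma)$, the last one possibly shorter. For $t\in[s,s']$, \eqref{ii} and $1/\mu\le r\le\sigma$ give
\[
|\Delta^v_s-\Delta^v_t|\lesssim r(1+\|\Delta_t\|),\qquad |\Delta^v_s-\Delta^v_t|\le L(r+|\Delta^x_t|)+\tfrac12|\Delta^v_t| .
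\]
By the second bound, $1+\|h\|\gtrsim1+\|\Delta_t\|$ on the segment from $\Delta_t$ to $(\Delta^x_t,\Delta^v_s)$. The mean value theorem and the first bound then yield
\begin{gather*}
\Big|\frac d{dt}m(\Delta^x_t,\Delta^v_s)-\Delta^v_t\cdot\nabla_xm(\Delta_t)\Big|\lesssim\mu r\,\omega_\sigma(\Delta_t),\\
|m(\Delta^x_{s'},\Delta^v_s)-m(\Delta_{s'})|\lesssim\frac r\sigma\,\omega_\sigma(\Delta_{s'}).
\end{gather*}
On an interval of full length, Lemma \ref{dist} bounds the last quantity by $C\mu r\int_s^{s'}\omega_\sigma(\Delta_t)\,dt$. On the last interval it is $\lesssim\omega_\sigma(\Delta_{t_1})$. Integrate in $t$ and sum. The terms $m(\Delta_{s'})-m(\Delta_s)$ telescope.
\end{proof}

\noindent\textbf{2.3} \textit{Compression on the set of uniqueness.}
\begin{lemma}\label{comp}
Assume \eqref{H1} and \eqref{H2}. Let $\Omega$ be a Borel set of data $z$ for which \eqref{ode} has a unique solution $Z(z)$ on $[0,t]$. Then $\Leb(\{z\in\Omega:Z_t(z)\in O\})\le e^{dC_0t}\Leb(O)$ for every Borel set $O$.
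\end{lemma}
\begin{proof}
Mollify $F$ in $(x,v)$. The resulting flows satisfy the bound, since $|\operatorname{div}_vF|\le dC_0$. By the Arzel\`a--Ascoli theorem and uniqueness, they converge to $Z(z)$ at each $z\in\Omega$. Fatou's lemma gives the claim for open $O$, and outer regularity gives it in general.
\end{proof}

\section{A Kakeya type estimate for well-spaced curves}
Throughout this section $\Gamma$ is an $(r,L)$-family, $r$ and $\mu$ are dyadic, and $r^{-1}\le\mu\le r^{-2}$. We put
\[
\theta=r^{2d}\,\#\Gamma,\qquad\rho_0=r^2\mu\in[r,1].
\]
For a function $G$ on $[0,1]\times\R^{2d}$, let $\|G\|_{(p)}=\|G\|_{L^p}+\|\nabla_vG\|_{L^p}$.

\begin{theorem}\label{xray}
Let $G(t,x,v)$ be real valued, Borel, and continuous in $(x,v)$, with $x$-spectrum in $\{\mu/2\le|\xi|\le2\mu\}$. For every $\eps>0$ and any intervals $J_Z\subset[0,1]$,
\begin{equation}\label{xr}
r^{2d}\sum_{Z\in\Gamma}\Big|\int_{J_Z}G(t,Z_t)\,dt\Big|\le C(d,L,\eps)\,\mu^\eps\Big((\rho_0\theta)^{1/2}\|G\|_{(2)}+\rho_0\theta\,\|G\|_{(\infty)}\Big).
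\end{equation}
\end{theorem}

The proof needs a density estimate. Fix $\Lambda\ge1$. For dyadic $\rho\in[\rho_0,1]$ let $\tau=1/(\mu\rho)$. A uniformly distributed family would put about $(\rho^2\tau/r^2)^d$ curves in each $(\rho,\tau)$-cell. Let $Z\in\Gamma$ and let $I\subset[0,1)$ be a dyadic interval of length $\tau$. We call the pair $(Z,I)$ \emph{heavy} if, at time $t_I$, the $(\rho,\tau)$-cell of $Z$ contains more than $\Lambda(\rho^2\tau/r^2)^d$ curves of $\Gamma$. Let $\mathcal Y_\rho$ be the set of heavy pairs.

\begin{lemma}\label{heavy}
For every $\eps>0$ there is $C_\eps=C(d,L,\eps)$ such that, with $\Lambda=C_\eps\mu^{3\eps}$,
\begin{equation}\label{hv}
\tau\,\#\mathcal Y_\rho\le\Lambda\,\frac{\rho_0}{\rho}\,\#\Gamma\qquad\text{for all dyadic }\rho\in[\rho_0,1].
\end{equation}
\end{lemma}
\begin{proof}
By (i), a $(\rho,\tau)$-cell contains at most $C\tau^{-d}(\rho^2\tau/r^2)^d$ curves. So for $C_\eps$ large there are no heavy pairs unless $\tau$ is smaller than any prescribed constant depending on $d,L,\eps$. Note that $\Lambda\ge\tau^{-3\eps}$. Suppose that \eqref{hv} fails. Let $K\ge2$ be a large integer, chosen in Step 5 in terms of $d$ and $\eps$, and put
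\[
N=K^2,\qquad S=\tau^{-1/N},\qquad \varpi=\big(4\log_2(2/\tau)\big)^N .
\]
We may assume that $S\ge2L$ and $2^N\varpi\le\tau^{-\eps}$. For $0\le j\le N$, let $\mathcal I_j$ be the partition of $[0,1)$ into dyadic intervals of length $\tau_j\in(S^{-j}/2,S^{-j}]$. Thus $\tau_0=1$ and $\tau_N=\tau$.

\textbf{Step 1:} \emph{Uniform branching in time.} For each $Z$, the heavy intervals and their ancestors in the $\mathcal I_j$ form a tree. We prune these trees successively for $j=N,\dots,1$. For each $Z$ and each interval of $\mathcal I_{j-1}$, we first keep only its children in even position or only those in odd position, whichever are more numerous. Next, we keep only the pairs (curve, parent) whose number of children lies in one range $[n_j,2n_j)$, chosen to retain the most leaves. Finally we discard children until exactly $n_j$ remain. Each level costs a factor at most $4\log_2(2/\tau)$.

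We obtain $\mathcal Y'\subset\mathcal Y_\rho$ with $\#\mathcal Y'\ge\varpi^{-1}\#\mathcal Y_\rho$. Every tree of $\mathcal Y'$ has the branching numbers $n_1,\dots,n_N$, where $n_j\le2S$. Two siblings in $\mathcal I_j$ are at distance at least $\tau_j$.

Let $u$ be the number of indices $j$ with $n_j=1$. Since \eqref{hv} fails,
\[
(2/S)^u\ge\prod_{j=1}^N\frac{n_j\tau_j}{\tau_{j-1}}=\tau\prod_{j=1}^Nn_j\ge\frac{\tau\,\#\mathcal Y'}{\#\Gamma}\ge\frac{\Lambda\rho_0}{\varpi\rho}.
\]
Put $y_j(\sigma)=j+2\log_S(r/\sigma)$. Then $S^{y_N(\rho)}=\rho_0/\rho$, and the last display gives
\begin{equation}\label{yu}
y_N(\rho)+u\le-\eps N .
\end{equation}
In particular $y_N(\rho)\le0$, so that $\rho S^{-K}\ge\rho S^{-N/2}\ge r$.

\textbf{Step 2:} \emph{The density function.} Choose $(Z,I_N)$ uniformly at random in $\mathcal Y'$, and let $I_j\in\mathcal I_j$ be the ancestor of $I_N$. For $r\le\sigma\le1$, let $W_j(\sigma)$ be the pair formed by $I_j$ and the $(\sigma,\tau_j)$-cell containing $Z$ at time $t_{I_j}$. It is a function of $(Z,I_j)$. Define
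\[
D_j(\sigma)=H(Z,I_j)-H(W_j(\sigma))-d\log(\sigma^2\tau_j/r^2).
\]
The first two terms together equal $H(Z\,|\,W_j(\sigma))$. By (i), a cell contains at most $C\tau_j^{-d}(\sigma^2\tau_j/r^2)^d$ curves. Hence
\begin{equation}\label{base}
D_j(\sigma)\le dj\log S+C .
\end{equation}
On the other hand, each value of $W_N(\rho)$ accounts for more than $\Lambda(\rho^2\tau/r^2)^d$ elements of $\mathcal Y_\rho$. This bounds the number of such values, and so
\begin{equation}\label{lower}
D_N(\rho)\ge\log\#\mathcal Y'-\log\#\mathcal Y_\rho+\log\Lambda\ge2\eps\log(1/\tau).
\end{equation}

\textbf{Step 3:} \emph{The short move.} We claim that, if $\sigma/S\ge r$,
\begin{equation}\label{short}
D_{j+1}(\sigma)\le D_j(\sigma/S)+\log n_{j+1}+C .
\end{equation}
A $(\sigma,\tau_{j+1})$-cell is covered by $O(S^d)$ $(\sigma/S,\tau_j)$-boxes. By Lemma \ref{dist}, $W_{j+1}(\sigma)$ therefore determines $W_j(\sigma/S)$ up to $O(S^d)$ values. Also $H(Z,I_{j+1})=H(Z,I_j)+\log n_{j+1}$. Finally, $\sigma^2\tau_{j+1}$ is comparable to $S(\sigma/S)^2\tau_j$. These three facts give \eqref{short}.

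\textbf{Step 4:} \emph{The long move.} Let $j\ge1$, $k=j+K\le N$, $n_{j+1}\ge2$ and $\sigma S^{-K}\ge r$. We claim that
\begin{equation}\label{long}
D_k(\sigma)\le\tfrac12D_j(\sigma)+\tfrac12D_j(\sigma S^{-K})+d\log S+C .
\end{equation}
In the tree of $Z$, let $I'_{j+1}$ be the sibling that follows $I_{j+1}$ in cyclic order. Choose $I'_k$ uniformly among the descendants of $I'_{j+1}$ in $\mathcal I_k$, with fresh randomness. Then $(Z,I'_k)$ has the same law as $(Z,I_k)$. With $n=n_{j+1}\cdots n_k$,
\begin{equation}\label{times}
H(I_k,I'_k\,|\,Z,I_j)=2\log n-\log n_{j+1}.
\end{equation}
Put $A=W_j(\sigma)$, $P=W_j(\sigma S^{-K})$ and $B=W_k(\sigma)$, and let $B'$ be defined like $B$ from $(Z,I'_k)$. By Lemma \ref{dist}, each of $B$ and $B'$ determines $A$ up to $O(1)$ values. Thus \eqref{submod} gives
\begin{equation}\label{up}
H(B,B')\le2H(B)-H(A)+C .
\end{equation}

Next, let $\Delta$ be the difference of two curves compatible with the same value of $(B,B')$. Put $t=t_{I_k}$ and $t'=t_{I'_k}$. Then $|\Delta^x_t|+|\Delta^x_{t'}|\lesssim\sigma\tau_k$ and $\tau_{j+1}\le|t-t'|\le\tau_j\le1/(2L)$. Integrating \eqref{ii},
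\[
|\Delta^x_{t'}-\Delta^x_t|\ge|t'-t|\Big(\tfrac12|\Delta^v_t|-L(r+|\Delta^x_t|)\Big).
\]
It follows that $|\Delta^v_t|\lesssim\sigma\tau_k/\tau_{j+1}+r\lesssim\sigma S^{1-K}$. So at time $t$ all compatible curves lie in $O(S^d)$ $(\sigma S^{-K},\tau_j)$-boxes. By Lemma \ref{dist}, $(B,B')$ determines $(P,I_k,I'_k)$ up to $O(S^d)$ values. Since $P$ is a function of $(Z,I_j)$, \eqref{times} yields
\[
H(B,B')\ge H(P,I_k,I'_k)-d\log S-C\ge H(P)+2\log n-(d+1)\log S-C .
\]
We combine this with \eqref{up} and with $H(Z,I_k)=H(Z,I_j)+\log n$, and obtain
\[
2H(Z\,|\,B)\le H(Z\,|\,A)+H(Z\,|\,P)+(d+1)\log S+C .
\]
The number $\sigma^2\tau_k$ is comparable to the geometric mean of $\sigma^2\tau_j$ and $(\sigma S^{-K})^2\tau_j$. This proves \eqref{long}.

\textbf{Step 5:} \emph{Iteration.} Start at $j=1$. As long as $j+K\le N$, pass to $j+1$ if $n_{j+1}=1$ (a short move), and to $j+K$ otherwise (a long move). Let $\gamma=K^{-3/2}$. We claim that if $j$ is reached after $m$ long moves and $u'$ short moves, then for all $\sigma\in[r,1]$,
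\begin{equation}\label{super}
D_j(\sigma)\le\Big(d(m+1)+dN(\cosh\gamma K)^m\,e^{\gamma(y_j(\sigma)+u'+2K)}\Big)\log S+Cj .
\end{equation}
If $j=1$, this follows from \eqref{base}. If $\sigma<rS^K$, then $y_j(\sigma)\ge-2K$ and it again follows from \eqref{base}. In the remaining cases we argue by induction on the number of moves. For a short move we use \eqref{short} and $y_j(\sigma/S)=y_{j+1}(\sigma)+1$. For a long move we use \eqref{long} and
\[
y_j(\sigma)=y_{j+K}(\sigma)-K,\qquad y_j(\sigma S^{-K})=y_{j+K}(\sigma)+K .
\]

The process ends at some $j_*>N-K$, with $u'\le u$ and $m\le K$. Hence $(\cosh\gamma K)^m\le e^{m\gamma^2K^2/2}\le2$. Put $\sigma_*=\rho S^{j_*-N}\ge r$. Applying \eqref{short} at the remaining levels,
\[
D_N(\rho)\le D_{j_*}(\sigma_*)+K\log S+CK,\qquad y_{j_*}(\sigma_*)\le y_N(\rho)+K .
\]
By \eqref{yu} and \eqref{super},
\[
D_N(\rho)\le\Big(d(K+1)+K+2dN\,e^{3K^{-1/2}-\eps K^{1/2}}\Big)\log S+CN .
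\]
Fix $K$ so large that the bracket is at most $\eps N$. Then $D_N(\rho)\le\eps\log(1/\tau)+CN$, which contradicts \eqref{lower} for small $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{xray}]
Take $\Lambda$ from Lemma \ref{heavy} and put $\ell=\log_2(2\mu)$. There are at most $\ell$ dyadic numbers in $[\rho_0,1]$. We may assume that the intervals $J_Z$ are half-open. Let $w_Z=\pm1$ be the sign of $\int_{J_Z}G(t,Z_t)\,dt$.

\textbf{Step 1:} \emph{Decomposition.} Let $Y_\rho(Z)$ be the union of the intervals $I$ with $(Z,I)\in\mathcal Y_\rho$. Let $E_\rho(Z)$ be the set of $t\in J_Z$ for which $\rho$ is the smallest dyadic number in $[\rho_0,1]$ with $t\notin Y_\rho(Z)$. The times of $J_Z$ that belong to no $E_\rho(Z)$ lie in $Y_1(Z)$. By \eqref{hv}, they contribute at most $\Lambda\rho_0\theta\|G\|_{L^\infty}$ to \eqref{xr}.

Fix $\rho$ and write $E(Z)=E_\rho(Z)$, a finite union of half-open intervals. We have
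\begin{gather}
r^{2d}\sum_Z|E(Z)|\le2\Lambda\theta\rho_0/\rho,\qquad r^{2d}\sum_Z\#\partial E(Z)\lesssim\ell\Lambda\mu\rho_0\theta,\label{mass}\\
r^{2d}\sum_{Z:\ t\in\overline{E(Z)}}\omega_\sigma(h-Z_t)\lesssim\Lambda\qquad\text{for all }t,\ h\text{ and }\rho\le\sigma\le1.\label{dens}
\end{gather}
The first bound is trivial for $\rho=\rho_0$. Otherwise it follows from $E(Z)\subset Y_{\rho/2}(Z)$ and \eqref{hv}. For the second, an endpoint of $E(Z)$ is an endpoint of $J_Z$ or of a heavy interval. Moreover $\#\mathcal Y_{\rho'}\le\Lambda\mu\rho_0\#\Gamma$ for each $\rho'$, and $\mu\rho_0\ge1$.

To prove \eqref{dens}, let $I\ni t$ be dyadic of length $\tau=1/(\mu\rho)$. Consider the curves with $t\in E(Z)$ that lie in a given $(\rho,\tau)$-box at time $t$. For each of them $(Z,I)$ is not heavy, and by Lemma \ref{dist} they occupy $O(1)$ cells at time $t_I$. Their number is therefore $\lesssim\Lambda r^{-2d}(\rho/\mu)^d$. Summing over a grid gives \eqref{dens} with $E(Z)$ in place of its closure. The closure is handled by a limit from the left in $t$.

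\textbf{Step 2:} \emph{A positive commutator.} Let $\nu_t=r^{2d}\sum_Zw_Z\mathbf 1_{E(Z)}(t)\,\delta_{Z_t}$. We prove that
\begin{equation}\label{mor}
\int_0^1\iint_{\mu/2\le|\xi|\le2\mu,\ |\zeta|\le1/\rho}\frac{|\hat\nu_t(\xi,\zeta)|^2}{\langle\zeta\rangle^2}\,d\xi\,d\zeta\,dt\lesssim\ell^2\Lambda^2\rho_0\theta .
\end{equation}
Let $\psi,\chi$ be smooth functions with values in $[0,1]$. We take $\psi=1$ on $\{1/2\le|\xi|\le2\}$ with support in $\{1/4\le|\xi|\le4\}$, and $\chi=1$ on $B_1$ with support in $B_2$. Define $m$ by
\[
\hat m(\xi,\zeta)=\psi(\xi/\mu)\,\frac{\xi\cdot\zeta}{\mu(1+\langle\zeta\rangle)}\,\chi(\rho\zeta).
\]
Since
\[
\xi\cdot\nabla_\zeta\frac{\xi\cdot\zeta}{1+\langle\zeta\rangle}=\frac{|\xi|^2}{1+\langle\zeta\rangle}-\frac{(\xi\cdot\zeta)^2}{\langle\zeta\rangle(1+\langle\zeta\rangle)^2}\ge\frac{|\xi|^2}{(1+\langle\zeta\rangle)^2},
\]
there is $c>0$ such that
\begin{equation}\label{pos}
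\xi\cdot\nabla_\zeta\hat m\ge\frac{c\mu}{\langle\zeta\rangle^2}\mathbf 1_{\{\mu/2\le|\xi|\le2\mu,\,|\zeta|\le1/\rho\}}-C\mu\rho\,\chi\Big(\frac\xi{4\mu}\Big)\chi\Big(\frac{\rho\zeta}2\Big).
\end{equation}
We integrate \eqref{pos} against $|\hat\nu_t|^2\,d\xi\,d\zeta\,dt$. The inverse Fourier transform of $\chi(\xi/4\mu)\chi(\rho\zeta/2)$ is $O(\omega_\rho)$. By \eqref{mass} and \eqref{dens}, the last term thus contributes $O(\Lambda^2\mu\rho_0\theta)$.

The left side of \eqref{pos} is the Fourier transform of $-h^v\cdot\nabla_xm(h)$. Up to a constant factor, it contributes
\begin{equation}\label{pairs}
r^{4d}\sum_{Z,Z'}w_Zw_{Z'}\int_{E(Z)\cap E(Z')}\Delta^v_t\cdot\nabla_xm(\Delta_t)\,dt,\qquad\Delta=Z-Z'.
\end{equation}
Write $\chi(\rho\zeta)=\chi(\zeta)+\sum_{\rho\le\sigma<1}(\chi(\sigma\zeta)-\chi(2\sigma\zeta))$, with $\sigma$ dyadic. As $\zeta/(1+\langle\zeta\rangle)$ is a symbol of order zero, this splits $m$ into at most $\ell$ functions of the form considered in Lemma \ref{transport}, with $\rho\le\sigma\le1$. We apply that lemma on each component of $E(Z)\cap E(Z')$. An endpoint of a component is an endpoint of one of the two sets and lies in the closure of the other. By \eqref{dens}, \eqref{mass} and $r\le\rho$, the modulus of \eqref{pairs} is
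\[
\lesssim\ell\Lambda\,r^{2d}\sum_Z\big(\#\partial E(Z)+\mu r|E(Z)|\big)\lesssim\ell^2\Lambda^2\mu\rho_0\theta .
\]
Dividing by $\mu$, we get \eqref{mor}.

\textbf{Step 3:} \emph{Conclusion.} Let $G_\rho$ be obtained from $G$ by the Fourier multiplier $\chi(2\rho\zeta)$. Then $|G-G_\rho|\lesssim\rho\|\nabla_vG\|_{L^\infty}$. By Parseval's identity, \eqref{mor} and \eqref{mass},
\[
\Big|\int_0^1\!\!\int G\,d\nu_t\,dt\Big|\lesssim\ell\Lambda(\rho_0\theta)^{1/2}\|G\|_{(2)}+\Lambda\rho_0\theta\|G\|_{(\infty)} .
\]
We sum over $\rho$ and rename $\eps$.
\end{proof}

\section{Quantitative estimates along almost every trajectory}
In this section $\kappa=(2\alpha-1)/8$. We first treat short time intervals. The exceptional set below is much smaller than the length of the interval, which will allow us to concatenate.

\begin{theorem}\label{shorttime}
Assume that $F$ satisfies \eqref{H1} and \eqref{H2} with $1/2<\alpha<1$, and vanishes outside a ball in $(x,v)$. There is $\delta_0>0$ with the following property. For every interval $[t_0,t_0+\delta]$ of dyadic length $\delta\le\delta_0$, there is an open set $\mathcal N\subset\R^{2d}$ with $\Leb(\mathcal N)\lesssim\delta^{1+\kappa}$ such that
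\[
\sup_{[t_0,t_0+\delta]}|Z'-Z|\le2|Z'_{t_0}-Z_{t_0}|+2\int_{t_0}^{t_0+\delta}|\ddot Y-F(t,Z'_t)|\,dt
\]
for every solution $Z$ on this interval with $Z_{t_0}\notin\mathcal N$, and every $Z'=(Y,\dot Y)$ with $Y\in W^{2,1}$.
\end{theorem}
\begin{proof}
We take $t_0=0$ and decrease $\delta_0$ when needed. If $G$ is $F_\mu$ or $\mu^{-1}\nabla_xF_\mu$, then \eqref{H1}, \eqref{H2} and the compact support give
\begin{equation}\label{LP}
\|G(t)\|_{L^p}+\|\nabla_vG(t)\|_{L^p}\lesssim\mu^{-\alpha},\qquad p=2,\infty .
\end{equation}

\textbf{Step 1:} \emph{Good solutions.} For a solution $Z=(X,V)$ on $[0,\delta]$, define
\[
\mathbf M_rG(Z)=\sup\Big|\int_JG(t,\gamma(t),\dot\gamma(t))\,dt\Big| .
\]
The supremum is over all closed intervals $J\subset[0,\delta]$ and all $\gamma\in C^1(J)$ with $|(\gamma,\dot\gamma)-Z|\le r$ on $J$. For dyadic $r\le1$, we call $Z$ \emph{regular at scale $r$} if
\begin{equation}\label{reg}
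\mathbf M_r(\nabla_xF_{1/r})(Z)\le\delta^\kappa r^\kappa,\qquad\mathbf M_rF_\mu(Z)\le\delta^\kappa r\mu^{-\kappa}\quad\text{for all }\mu\ge1/r .
\end{equation}
We call $Z$ \emph{$r$-good} if it is regular at all dyadic scales in $[r,1]$. Every solution is $\delta$-good. Indeed, for $r\ge\delta$ the bound \eqref{LP} gives \eqref{reg} with $C\delta r^{\alpha-\kappa-1}\le C\delta^{\alpha-\kappa}\le\delta^\kappa$ in place of $\delta^\kappa$.

\textbf{Step 2:} \emph{Stability down to scale $r$.} Let $Z$ be $r$-good, let $Z'=(Y,\dot Y)$ with $Y\in W^{2,1}$, and put $\Delta=Z'-Z$ and $e=\int_0^\delta|\ddot Y-F(t,Z'_t)|\,dt$. We claim that
\begin{equation}\label{stabA}
\sup_{[0,\delta]}|\Delta|\le2|\Delta_t|+2e+r\qquad\text{for all }t\in[0,\delta].
\end{equation}
If $Z'$ is also an $r$-good solution, we claim moreover that
\begin{equation}\label{stabB}
|\Delta^v_s-\Delta^v_t|\lesssim r+|\Delta^x_t|+|s-t|\,|\Delta^v_t|\qquad\text{for all }s,t\in[0,\delta].
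\end{equation}
Let $J=[t_1,t_2]\subset[0,\delta]$. For the first claim, let $b$ be the smallest dyadic number with $b\ge r+\sup_J|\Delta|$. For the second, let it be the smallest with $b\ge r+\sup_J|\Delta^x|+\int_J|\Delta^v|$. In both cases we show that
\begin{equation}\label{incr}
\Big|\int_J\big(F(t,Z'_t)-F(t,Z_t)\big)dt\Big|\lesssim\delta^\kappa b+\int_J|\Delta^v|\,dt .
\end{equation}
This is clear if $b>1$, so let $r\le b\le1$.

For $\mu\ge1/b$, both $\int_JF_\mu(t,Z_t)\,dt$ and $\int_JF_\mu(t,Z'_t)\,dt$ have modulus at most $\delta^\kappa b\mu^{-\kappa}$. In the first case this follows from the regularity of $Z$ at scale $b$, because $|\Delta|\le b$ on $J$. In the second case it follows from the regularity of each curve separately.

For $\mu<1/b$, put $\Theta(s,y)=\int_{t_1}^sF_\mu(t,X_t+y,V_t)\,dt$. Regularity at scale $1/\mu$, applied to $\gamma=X+y$, gives $|\nabla_y\Theta|\le\delta^\kappa\mu^{-\kappa}$ for $|y|\le b$. By the chain rule,
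\begin{multline*}
\int_J\big(F_\mu(t,X_t+\Delta^x_t,V_t)-F_\mu(t,X_t,V_t)\big)dt\\
=\Theta(t_2,\Delta^x_{t_2})-\Theta(t_2,0)-\int_J\nabla_y\Theta(t,\Delta^x_t)\,\Delta^v_t\,dt ,
\end{multline*}
which has modulus at most $2\delta^\kappa b\mu^{-\kappa}$. Replacing $V_t$ by $\dot Y(t)$ in the first integrand costs $C\mu^{-\alpha}\int_J|\Delta^v|$. Summing over $\mu$ gives \eqref{incr}.

In the first case, \eqref{incr} shows that $|\Delta_s-\Delta_t|\le e+C\delta^\kappa(r+\sup_{[0,\delta]}|\Delta|)$ for all $s,t$. This gives \eqref{stabA} once $C\delta^\kappa\le1/2$. In the second case, let $J$ have endpoints $s,t$ and put $o=\sup_J|\Delta^v-\Delta^v_t|$. Applying \eqref{incr} to subintervals,
\[
o\lesssim r+|\Delta^x_t|+\int_J|\Delta^v|\le r+|\Delta^x_t|+|J|\,|\Delta^v_t|+\delta o .
\]
We absorb the last term and get \eqref{stabB}.

\textbf{Step 3:} \emph{Few solutions fail at the next scale.} Let $r<\delta$ and $\mu\ge1/r$ be dyadic. Let $G$ be $F_\mu$ or, when $\mu=1/r$, also $\mu^{-1}\nabla_xF_\mu$. Denote by $\mathcal F$ the set of $2r$-good solutions with $\mathbf M_rG(Z)>\delta^\kappa r\mu^{-\kappa}$. If $\mathcal F$ is not empty, then \eqref{LP} forces $r\le\mu^{\kappa-\alpha}$, and in particular $\mu\le r^{-2}$. Since $\mu>1/\delta$, the threshold $\delta^\kappa r\mu^{-\kappa}$ is at least $r\mu^{-2\kappa}$.

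Take any finite subset of $\mathcal F$ whose initial data are $20r$-separated. By \eqref{stabA}, its elements stay $9r$-separated on $[0,\delta]$. Extend them to $[0,1]$ with constant velocity. Then they stay more than $4r$ apart, and \eqref{stabB} remains valid on $[0,1]$.

For each of these solutions choose $J$ and $\gamma$ with $|\int_JG(t,\gamma,\dot\gamma)\,dt|>r\mu^{-2\kappa}$, admissible in the definition of $\mathbf M_r$. Extend $\gamma$ to a $C^1$ curve on $[0,1]$ so that $\gamma-X$ is affine on each side of $J$. Then $|(\gamma,\dot\gamma)-Z|\le2r$ on $[0,1]$. Hence the curves $(\gamma,\dot\gamma)$ are distinct and form an $(r,L)$-family $\Gamma$, with $L$ independent of $r$, $\mu$ and $\delta$.

Let $\theta=r^{2d}\#\Gamma$. We apply Theorem \ref{xray} with $\eps=\kappa$ to the components of $G\mathbf 1_{[0,\delta]}(t)$. By \eqref{LP},
\[
\theta\,r\mu^{-2\kappa}\lesssim\mu^{\kappa-\alpha}\big(r(\mu\delta\theta)^{1/2}+r^2\mu\theta\big).
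\]
Using $\alpha=\frac12+4\kappa$ and $r\le\mu^{\kappa-\alpha}$, this becomes $\theta\lesssim\mu^{-\kappa}(\delta\theta)^{1/2}+\mu^{-4\kappa}\theta$. The last term is absorbed because $\mu>1/\delta$. Thus $\theta\lesssim\delta\mu^{-2\kappa}$. Taking a maximal separated subset, we cover the initial data of $\mathcal F$ by open balls of radius $20r$ and total measure $\lesssim\delta\mu^{-2\kappa}$.

\textbf{Step 4:} Let $\mathcal N$ be the union of these balls over all $r$, $\mu$ and $G$. Then
\[
\Leb(\mathcal N)\lesssim\sum_{\mu>1/\delta}\delta\mu^{-2\kappa}\log\mu\lesssim\delta^{1+\kappa}.
\]
A solution with $Z_0\notin\mathcal N$ is $\delta$-good, and by induction it is $r$-good for every dyadic $r$. We let $r\to0$ in \eqref{stabA}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
After rescaling time we may take $T=1$. Let $g(z)$ be the infimum of the $\lambda\ge0$ such that some solution from $z$ satisfies \eqref{main} with constant $e^\lambda$ for all $Z'$. If $g(z)<\infty$, this solution is the only one, as we see by taking for $Z'$ another solution. The function $g$ is lower semicontinuous by the Arzel\`a--Ascoli theorem. It remains to prove \eqref{tail}, and only for large $\lambda$.

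Let $z\in B_R$, and let $Q$ denote the bracket in \eqref{main}. By \eqref{H1} and Gronwall's lemma, $\sup|Z|\le C(R)$ and $\sup|Z'|\le C(R)(1+Q)$. So \eqref{main} holds with a constant $C(R)$ when $Q\ge1$, while curves with $Q\le1$ stay in a fixed ball. We may therefore multiply $F$ by a smooth cutoff equal to $1$ on that ball.

Fix a dyadic $\delta\le\delta_0$, and let $\mathcal N_j$ be the set given by Theorem \ref{shorttime} for $[j\delta,(j+1)\delta]$. Put $\Omega_0=\R^{2d}$ and
\[
\Omega_{j+1}=\{z\in\Omega_j:Z_{j\delta}(z)\notin\mathcal N_j\}.
\]
By induction, $\Omega_j$ is closed, and for $z\in\Omega_j$ the solution is unique on $[0,j\delta]$ and satisfies \eqref{main} there with constant $2^j$. By Lemma \ref{comp}, $\Leb(\Omega_j\setminus\Omega_{j+1})\lesssim\delta^{1+\kappa}$. Summing over $j<1/\delta$, we find that \eqref{main} holds with constant $2^{1/\delta}$ outside a set of measure $\lesssim\delta^\kappa$. Choosing $\delta$ comparable to $1/\lambda$ gives \eqref{tail}.
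\end{proof}

\section{Well-posedness of flows, the Liouville equation and geodesics}
\noindent\textbf{5.1} \textit{Flows and the Liouville equation.} Let $F$ be as in the Main Theorem, and let $Z(z)$ be the solution of \eqref{ode}, defined for almost every $z$. By Lemma \ref{comp} it is a regular Lagrangian flow of $\mathbf B$. Any other choice of one solution for each datum agrees with it almost everywhere.

\begin{proposition}
\textup{(a)} Let $(f_t)_{t\in[0,T]}$ be a narrowly continuous family of finite nonnegative measures solving \eqref{liou}, with $f_0\ll\Leb$. Then $f_t=(Z_t)_\#f_0$ for all $t$.

\textup{(b)} Let $Z'$ be a flow of $(v,F')$ with $(Z'_t)_\#\Leb\le L'\Leb$, where $F'$ is any Borel force. Assume that $Z'_t(B_R)\subset B_{R'}$ for all $t$. Then, for $0<\eta<1/2$,
\[
\Leb\big(\{z\in B_R:\sup_t|Z'_t(z)-Z_t(z)|>\eta^{1/2}\}\big)\le\frac{C(R)}{|\log\eta|^{\kappa}}+\frac{L'}{\eta}\|F'-F\|_{L^1([0,T]\times B_{R'})} .
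\]
\end{proposition}
\begin{proof}
(a) The field $\mathbf B$ grows at most linearly. By Ambrosio's superposition principle \cite{AC}, there is then a finite measure on its integral curves whose marginal at each time $t$ is $f_t$. Since $f_0\ll\Leb$, almost every such curve starts at a point where $g<\infty$. It therefore equals $Z(z)$.

(b) If $e^{g(z)}\le\eta^{-1/2}$ and $z$ belongs to the set on the left, then \eqref{main} gives $\int_0^T|F'-F|(t,Z'_t(z))\,dt>\eta$. We conclude by \eqref{tail} and Chebyshev's inequality.
\end{proof}

\noindent\textbf{5.2} \textit{Geodesics.}
\begin{proof}[Proof of Proposition \ref{geo}]
We may assume $\alpha<1$. Replacing $w$ by $-w$, it suffices to treat positive times. In a chart, the geodesic equation has the form \eqref{ode} with $F$ quadratic in $v$ and $C^\alpha$ in $x$. Cover $TM$ by countably many open sets $O_k$, on each of which it agrees with an equation whose force is compactly supported and satisfies \eqref{H1} and \eqref{H2}. Let $\Phi^k$ be the flow of that equation on $[0,1]$, and let $N_k$ be its null set of non-uniqueness.

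An itinerary consists of rational times $0=t_0<\dots<t_m$, with steps at most $1$, and indices $k_0,\dots,k_{m-1}$. Given an itinerary, put $w_0=w$ and $w_{i+1}=\Phi^{k_i}_{t_{i+1}-t_i}(w_i)$ as long as $w_i\in O_{k_i}\setminus N_{k_i}$. By Lemma \ref{comp}, the set of $w$ for which this procedure meets some $N_{k_i}$ is null. Let $w$ lie outside all these countably many null sets.

Let $c$ be a geodesic with $\dot c(0)=w$, defined up to some rational time. Choose an itinerary ending at that time such that $\dot c([t_i,t_{i+1}])\subset O_{k_i}$ for all $i$. By induction, $\dot c(t_i)=w_i\notin N_{k_i}$. Another geodesic with velocity $w_i$ at time $t_i$ coincides with $c$ as long as its velocity stays in $O_{k_i}$, and hence on all of $[t_i,t_{i+1}]$ where it is defined. This proves the proposition.
\end{proof}

\section{Appendix}
\begin{proof}[Proof of Proposition \ref{counter}]
We use a random potential with one active scale at a time, as in the first order examples of \cite{CHR}. The mechanism in each layer is stochastic acceleration \cite{KP}. Adding variables on which $U$ does not depend, we reduce the first assertion to $d=2$. We use coordinates $(s,y)$.

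\textbf{Step 1:} \emph{The potential.} For $n\ge n_0$, where $n_0\ge12$ is large, let
\[
\lambda_n=2^{n^2},\quad s_n=2^{-n},\quad N_n=2^{-8n}\lambda_n,\quad w_n=2^{5n}\lambda_n^{-1},\quad\eps_n=w_nN_n^{-1/2}=2^{9n}\lambda_n^{-3/2}.
\]
Take $0\le\chi\in C_c^\infty(0,1)$ with $\int\chi=1$, and $\phi\in C_c^\infty(-2,2)$ with $\phi'\ge1$ on $[-1,1]$. With independent uniform signs $\gamma_{njp}$, set
\[
U=\sum_{n\ge n_0}U_n,\qquad U_n(s,y)=\eps_n\sum_{j=0}^{N_n-1}\sum_{p\in\mathbb Z}\gamma_{njp}\,\chi(\lambda_n(s-s_n)-j)\,\phi(\lambda_ny-p).
\]
The layer $U_n$ is supported in $s_n<s<s_n+2^{-8n}$, and $\|U_n\|_{C^{1,\alpha}}\lesssim2^{9n}\lambda_n^{\alpha-1/2}$. Hence $U\in C^{1,\alpha}$ for all $\alpha<1/2$.

Let $\Omega$ be the set of data with $-1<s<0$, $|y|<1$, $\dot s>0$, energy $E\in(1,2)$ and slope $|\dot y/\dot s|<1/4$. We consider trajectories for the smooth potentials $U^m=\sum_{n_0\le n\le m}U_n$. Written as graphs $y(s)$, they satisfy
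\[
y''=-\frac{1+y'^2}{2(E-U^m)}\big(\partial_yU^m-y'\partial_sU^m\big).
\]
Fix $n\le m$ and drop it from the notation. Let $\vartheta_j=\lambda y$ and $u_j=y'$ at $s=s_n+j/\lambda$. We expand to first order in $\eps$ and integrate the term $\partial_sU$ by parts along the free path. As long as $|u_j|\le1/2$, this gives
\begin{equation}\label{kick}
\vartheta_{j+1}=\vartheta_j+u_j+O(\eps),\qquad u_{j+1}=u_j+\eps\sum_p\gamma_{jp}\Psi(\vartheta_j-p,u_j)+O(\eps^2),
\end{equation}
where
\[
\Psi(\vartheta,u)=-\frac{(1+u^2)^2}{2E}\int_0^1\chi(q)\,\phi'(\vartheta+uq)\,dq .
\]
Note that $|\Psi|\ge1/4$ for $|\vartheta|\le1/2$, and $\Psi=0$ for $|\vartheta|\ge3$. The total change of slope is at most $C\sum_nN_n\eps_n\le1/4$ for large $n_0$. So the slope always stays below $1/2$, and $\dot s\ge1$.

\textbf{Step 2:} \emph{One layer.} Consider two such trajectories with the same energy, and condition on the signs of the layers crossed before $U_n$. Suppose that their heights at $s_n$ differ by at least $20/\lambda_n$. We claim that, with probability at least $1-C4^{-n}$, their heights at $s_{n-1}$ differ by at least $20/\lambda_{n-1}$.

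Write $\|\cdot\|$ for the conditional $L^2$ norm, and put $\bar\vartheta_j=\vartheta_0+ju_0$. The sums in \eqref{kick} are bounded martingale differences, and $N\eps^2=w^2$. Hence $\|u_j-u_0\|\lesssim w$ and $\|\vartheta_j-\bar\vartheta_j\|\lesssim Nw=2^{-3n}$. Using orthogonality once more,
\[
\Big\|u_N-u_0-\eps\sum_{j,p}\gamma_{jp}\Psi(\bar\vartheta_j-p,u_0)\Big\|\lesssim2^{-3n}w .
\]
The motion is free from $s_n+2^{-8n}$ to $s_{n-1}=2s_n$. So the difference of the two heights at $s_{n-1}$ equals
\[
c+s_nw\Big(N^{-1/2}\sum_{j,p}c_{jp}\gamma_{jp}+\mathcal E\Big),\qquad\|\mathcal E\|\lesssim2^{-3n}.
\]
Here $c$ and $c_{jp}=\Psi(\bar\vartheta_j-p,u_0)-\Psi(\bar\vartheta'_j-p,u'_0)$ are fixed by the conditioning, and primes refer to the second trajectory.

The function $j\mapsto\bar\vartheta_j-\bar\vartheta'_j$ is affine and has modulus at least $20$ at $j=0$. For $j\ge0$, its modulus is below $4$ at most on an interval $(j_1,3j_1/2)$. So it is at least $4$ for at least half of the indices $j<N$. For each of these, $|c_{jp}|\ge1/4$ when $p$ is an integer nearest to $\bar\vartheta_j$.

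The Littlewood--Offord inequality of Erd\H os \cite{Erd} states that a sum of $M$ independent signs, with coefficients of modulus at least $1$, falls in a given interval of length $1$ with probability $O(M^{-1/2})$. Therefore $N^{-1/2}\sum c_{jp}\gamma_{jp}$ falls in a given interval of length $4^{-n}\ge N^{-1/2}$ with probability $O(4^{-n})$. Also $|\mathcal E|\le4^{-n}$ outside an event of probability $O(4^{-n})$. Since $20/\lambda_{n-1}=10\cdot4^{-n}s_nw$, the claim follows.

\textbf{Step 3:} \emph{Conclusion.} For $z\in\Omega$, consider the trajectories for $U^m$ issued from $z$ and from its translate by $20/\lambda_m$ in $y$. They move freely until $s=s_m$. Let $A_m(z)$ be the event that their heights at $s_{n_0-1}$ differ by at least $20/\lambda_{n_0-1}$. By Step 2, it has probability at least $1/2$ when $n_0$ is large. So with probability at least $1/2$ it occurs for infinitely many $m$. By Fubini's theorem, we can fix the signs so that this happens for all $z$ in a set of positive measure.

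For such $z$, use that $\nabla U^m\to\nabla U$ uniformly. A subsequence of the pairs converges on $[0,2]$ to two solutions of $\ddot X=-\nabla U(X)$ with datum $z$, which cross $s=s_{n_0-1}$ at different heights.

Finally, in any dimension $d\ge2$, Fubini's theorem gives an energy level $E>\sup U$ in which these data have positive measure. The trajectories of energy $E$ are reparametrized geodesics of the Jacobi metric $(E-U)|dx|^2$. Rescaling the initial velocities, we obtain a set of positive measure in the tangent bundle from which geodesics branch.
\end{proof}

\end{document}
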